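\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,mathtools,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\disc}{\mathcal{B}}
\newcommand{\Haus}{\mathcal{H}^1}
\newcommand{\Ju}{J^{\uparrow}}
\newcommand{\Jd}{J^{\downarrow}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\mass}{\mathfrak{m}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\title[A Single Finite Entropy Production]{On Structure, Uniqueness and Stability for Conservation Laws with a Single Finite Entropy Production}
\author{Claude}
\date{Autonomous unpublished manuscript}

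\begin{document}

\begin{abstract}
For a scalar conservation law with convex flux, one entropy inequality implies all the others. We show that this is a special case of an identity which needs no sign condition. Suppose that a bounded weak solution produces one strictly convex entropy at a rate given by a signed Radon measure. Then the production of every convex $C^1$ entropy dominated by this one is also a measure. It is carried by countably many Lipschitz curves and is given by the chain rule. No trace property, kinetic formulation, or smoothness of the flux is assumed. In particular, one uniformly convex entropy with finite production forces finite production for all smooth entropies. Uniqueness holds whenever the error in a single entropy inequality gives no mass to Lipschitz curves. For uniformly convex flux and entropy, we bound the $L^1$ distance to the Kruzhkov solution by the square root of the positive entropy production. The exponent $1/2$ is optimal.
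\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the Cauchy problem
\begin{align}\label{cl}
\begin{cases}
u_t+(A(u))_x=0,\\
u(x,0)=u^0(x),
\end{cases}
\end{align}
with $u^0\in L^\infty(\R)$ and a convex \emph{flux} $A:\R\to\R$. Unless we say otherwise, $A$ need not be differentiable or strictly convex. By a \emph{weak solution in an open set} $\Omega\subset\R^2$ we mean a function $u\in L^\infty_{\rm loc}(\Omega)$ solving the first line of \eqref{cl} in $\mathcal D'(\Omega)$. We always work with the representative for which $t\mapsto u(\cdot,t)$ is, locally, weak* continuous. A \emph{weak solution of \eqref{cl}} is a bounded weak solution in $\R\times(0,\infty)$ which tends weak* to $u^0$ as $t\to0^+$.

To a locally Lipschitz \emph{entropy} $\zeta:\R\to\R$ we attach the \emph{entropy flux} $q_\zeta(v)\coloneqq\int_0^v\zeta'A'$ and the \emph{entropy production}
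\begin{align}
\mu_\zeta\coloneqq\partial_t\zeta(u)+\partial_xq_\zeta(u)\in\mathcal D'(\Omega).
\end{align}
The solution is \emph{entropic} for $\zeta$ if $\mu_\zeta\le0$. Exactly one weak solution of \eqref{cl} is entropic for all convex $\zeta$ and attains its data in $L^1_{\rm loc}$ \cite{Kr}. We call it the \emph{Kruzhkov solution}. If $A\in C^2$ and $A''>0$, it is also characterized by Ole\u{\i}nik's condition E, namely $u_x\le C/t$ \cite{Ol}.

Panov \cite{Pa94} discovered that, for a smooth strictly convex flux, the inequality $\mu_\eta\le0$ for one strictly convex $\eta$ already selects this solution. Krupa and Vasseur \cite{KV} obtained the same conclusion from the theory of relative entropy with shifts, for $A,\eta\in C^2$ and solutions with a strong trace property. De Lellis, Otto and Westdickenberg \cite{DOW04} allowed an error term in the case of Burgers' equation. The most general theorem of this kind known to us is due to Cao and Chen \cite{CC}. For any convex $A$ and strictly convex $\eta$, they prove that a locally bounded weak solution is entropic for all convex entropies if
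\begin{align}\label{density_condition}
\mu_\eta\le\mu,\qquad\text{where}\qquad\liminf_{r\to0^+}\frac{\mu(\disc_r(z))}{r}=0\quad\text{at every }z\in\Omega.
\end{align}
Here $\mu\geq0$ is a Radon measure and $\disc_r(z)$ is an open disc.

Each of these hypotheses rules out non-entropic shocks. In large deviation theory such shocks do occur, and their cost is the positive part $\mu_\eta^+$ of the production of one physical entropy \cite{Va,BBMN}. So it is natural to ask what can be said when $\mu_\eta$ is merely a Radon measure. (Radon measures are locally finite and may be signed.) A structure theory exists under the stronger assumption that $\mu_\zeta$ is a measure for \emph{every} smooth $\zeta$, which provides a kinetic formulation. In that class there is a rectifiable jump set \cite{DOW03}, and Marconi \cite{Ma} proved that it carries all the entropy production for Burgers' equation, noting that his method covers uniformly convex fluxes. See \cite{AMT} for further results in the same class.

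Less is known with one entropy. For Burgers' equation and $\eta(v)=v^2/2$, Lamy and Otto \cite{LO} showed that the non-Lebesgue points have dimension at most one. They also bounded the local space-time $L^1$ distance from $u$ to an entropy solution by
\begin{align}\label{LO_estimate}
C(1+\|\mu_\eta\|)^{1/5}\,\|\mu_\eta^+\|^{1/64}.
\end{align}

In this paper we compute the entropy productions exactly, assuming only that one of them is a measure. The statement uses the following objects, which make sense for every weak solution.

\begin{definition}
Wherever the limits exist, put
\begin{align*}
u_\pm(x,t)\coloneqq\lim_{y\to0^+}\frac1y\int_0^yu(x\pm y',t)\,dy'.
\end{align*}
The \emph{jump set} $J$ consists of the points where both limits exist, $u_-\ne u_+$, and $A$ is not affine between $u_-$ and $u_+$. It splits into $\Ju\coloneqq J\cap\{u_-<u_+\}$ and $\Jd\coloneqq J\cap\{u_->u_+\}$.

A \emph{Lipschitz graph} is a set $\{(x,t)\in\Omega:x=h(t)\}$ with $h$ Lipschitz. For a Borel set $E$ contained in countably many Lipschitz graphs, put
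\begin{align*}
\lambda(E)\coloneqq\int_\R\#\{x:(x,t)\in E\}\,dt.
\end{align*}
Thus $\lambda$ is the measure $dt$ on each graph. Finally, for $a\ne b$ put
\begin{align*}
\sigma(a,b)\coloneqq\frac{A(b)-A(a)}{b-a},\qquad
D_\zeta(a,b)\coloneqq q_\zeta(b)-q_\zeta(a)-\sigma(a,b)\big(\zeta(b)-\zeta(a)\big).
\end{align*}
On $J$ we abbreviate $D_\zeta(u_-,u_+)$ to $D_\zeta$.
\end{definition}

\begin{theorem}[Main theorem]\label{main}
Let $A$ be convex and let $u$ be a weak solution in $\Omega$. Suppose that $\mu_\eta$ is a Radon measure for one strictly convex $\eta:\R\to\R$.
\begin{enumerate}[label=(\alph*)]
\item The set $J$ is contained in countably many Lipschitz graphs, and $|D_\eta|\,\lambda\res J\le|\mu_\eta|$.
\item Let $\zeta\in C^1(\R)$ be convex. Then $\mu_\zeta$ is a Radon measure if and only if $D_\zeta$ is locally integrable with respect to $\lambda\res J$. In that case
\begin{align}\label{chain_rule}
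\mu_\zeta=D_\zeta(u_-,u_+)\,\lambda\res J.
\end{align}
This applies whenever $\zeta''\le\kappa\eta''$, as measures, on an interval containing the values of $u$, for some constant $\kappa$. Then $\mu_\zeta^+\le\kappa\mu_\eta^+$ and $\mu_\zeta^-\le\kappa\mu_\eta^-$.
\item The solution $u$ is entropic for every convex entropy if and only if $\mu_\eta^+$ vanishes on every Lipschitz graph.
\end{enumerate}
\end{theorem}

\begin{corollary}[Uniqueness]\label{uniqueness}
Let $A$ be convex, $\eta$ strictly convex, and $u$ a weak solution of \eqref{cl}. Suppose that $\mu_\eta\le\mu$ in $\R\times(0,\infty)$ for a Radon measure $\mu\ge0$ which vanishes on every Lipschitz graph. Then $u$ is the Kruzhkov solution.
\end{corollary}

The case $\mu=0$ contains the main theorem of \cite{KV}. Condition \eqref{density_condition} is also a special case. Indeed, under that condition the restriction of $\mu$ to a Lipschitz graph projects to a measure on the time axis whose lower symmetric derivative is everywhere zero, so the restriction vanishes. Corollary \ref{uniqueness} also admits every measure with an $L^1_{\rm loc}$ density, and length measure on any purely unrectifiable Borel set of finite length. Measures of both types can violate \eqref{density_condition}.

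\begin{corollary}[One entropy controls all entropies]\label{all_entropies}
In the setting of Theorem \ref{main}, suppose that $|u|\le B$ and $\eta''\ge c>0$ on $[-B,B]$. Then for every $\zeta\in C^2(\R)$ the production $\mu_\zeta$ is a Radon measure, \eqref{chain_rule} holds, and
\begin{align*}
|\mu_\zeta|\le c^{-1}\max_{[-B,B]}|\zeta''|\;|\mu_\eta|.
\end{align*}
\end{corollary}

For example, let $A(v)=\eta(v)=v^2/2$. As soon as $\mu_\eta$ is a measure, we have
\begin{align*}
\mu_\eta=\tfrac1{12}(u_+-u_-)^3\,\lambda\res J,\qquad\sup_{|\zeta''|\le1}|\mu_\zeta|=|\mu_\eta|.
\end{align*}
The one-entropy hypothesis of \cite{LO} and the all-entropy hypothesis of \cite{DOW03,Ma} are therefore locally equivalent for Burgers' equation.

Our last result makes uniqueness quantitative. A \emph{potential} of $u$ is a locally Lipschitz function $\Phi$ with
\begin{align}\label{potential}
\Phi_x=u,\qquad\Phi_t=-A(u).
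\end{align}

\begin{theorem}[Sharp stability]\label{stability}
Let $A,\eta\in C^2(\R)$ with $A'',\eta''>0$. Let $u$ be a weak solution of \eqref{cl} such that $|u|\le B$ and $\mu_\eta$ is a Radon measure in $\R\times(0,\infty)$. Let $\bar u$ be the Kruzhkov solution, and let $\Phi,\bar\Phi$ be potentials of $u,\bar u$ which agree at $t=0$. For $R,T>0$ put
\begin{gather*}
s\coloneqq\max_{[-B,B]}|A'|,\qquad\kappa\coloneqq\max_{[-B,B]}A''/\eta'',\\
\Delta\coloneqq\{(x,t):0<t<T,\ |x|\le R+s(T-t)\}.
\end{gather*}
Then $\Phi\le\bar\Phi$ and
\begin{align}\label{weak_stability}
\int_{-R}^R(\bar\Phi-\Phi)(x,T)\,dx\le\kappa\int_\Delta(T-t)\,d\mu_\eta^+.
\end{align}
If $R\ge T$, then, with $C$ depending only on $A$, $\eta$ and $B$,
\begin{align}\label{strong_stability}
\int_{-R}^R|u(x,T)-\bar u(x,T)|\,dx\le C\sqrt{R\,\mu_\eta^+(\Delta)}.
\end{align}
Equality can occur in \eqref{weak_stability} with both sides positive. The exponent $1/2$ of $\mu_\eta^+(\Delta)$ in \eqref{strong_stability} cannot be increased.
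\end{theorem}

For the Cauchy problem, this replaces the exponent $1/64$ of \eqref{LO_estimate} by the optimal one. Moreover, \eqref{strong_stability} holds at a fixed time and does not involve $\mu_\eta^-$.

We point out two limitations. All solutions here are locally bounded, whereas \cite{DOW04,CC} also treat certain unbounded ones. In addition, we rely on the potential \eqref{potential}, which Krupa and Vasseur avoid with a view to systems. We make no claim about systems.

The proof follows the local minima of $x\mapsto\Phi(x,t)-kx+A(k)t$ for each constant $k$. For any weak solution, the production of the entropy $(u-k)_+$ is at most the total speed at which these minima descend (Lemma \ref{descent}). This bound does not presuppose that the production is a measure, and it takes the place of the kinetic formulation. A test function from \cite{ALR,DOW04} shows that $\mu_\eta^+$ has positive one-dimensional density at each descending minimum. Such points form a set of $\sigma$-finite length. As a result, for all but countably many $k$, only the minima located at corners of $\Phi(\cdot,t)$ contribute. Corners lie on Lipschitz curves, where the production can be computed.

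Section \ref{prelim} fixes notation and collects elementary facts. Section \ref{curves} constructs the curves. In Section \ref{mainprop_section} we prove matching upper and lower bounds for the entropy production, and in Section \ref{conclusion} we deduce Theorem \ref{main} and its corollaries. Section \ref{stability_section} proves Theorem \ref{stability}, using two lemmas whose proofs are in the appendix.

\section{Preliminaries}\label{prelim}

Theorem \ref{main} is local. Until Section \ref{conclusion} we work in an open rectangle $Q=(x_0,x_1)\times(t_0,t_1)$ compactly contained in $\Omega$, on which $|u|\le B$. We fix a Lipschitz potential $\Phi$ on $Q$. Our representative of $u$ satisfies $u(\cdot,t)=\Phi_x(\cdot,t)$ for every $t$. Since $\Phi$ is continuous, $\Ju$, $\Jd$ and $u_\pm$ are Borel. When $\mu_\zeta$ is a measure, mollification allows us to test it with compactly supported Lipschitz functions.

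For a convex function $\zeta$, the symbol $\zeta'$ means the right derivative and $\zeta''$ is a nonnegative measure. As in \cite{KV}, we use the relative quantities
\begin{align*}
\zeta(v|k)&\coloneqq\zeta(v)-\zeta(k)-\zeta'(k)(v-k)\ge0,\\
q_\zeta(v;k)&\coloneqq q_\zeta(v)-q_\zeta(k)-\zeta'(k)(A(v)-A(k)).
\end{align*}
This also defines $A(v|k)$. For $a<b$, the height of the chord above the graph of $A$ is
\begin{align*}
\beta_{a,b}(k)\coloneqq\big(A(a)+\sigma(a,b)(k-a)-A(k)\big)\one_{[a,b]}(k).
\end{align*}
By concavity, $\beta_{a,b}>0$ on $(a,b)$ unless $A$ is affine on $[a,b]$.

\begin{lemma}[Identities for entropies]\label{algebra}
Let $\zeta$ be convex. For $a<b$,
\begin{align}\label{D_formula}
D_\zeta(a,b)=-D_\zeta(b,a)=\int\beta_{a,b}(k)\,\zeta''(dk)\ge0.
\end{align}
The inequality is strict if $\zeta$ is strictly convex and $A$ is not affine on $[a,b]$. Furthermore,
\begin{align}
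(v-k)q_\zeta(v;k)-(A(v)-A(k))\zeta(v|k)&\ge0&&(v,k\in\R),\label{commutator}\\
|q_\zeta(v;k)-A'(k)\zeta(v|k)|&\le C_\zeta A(v|k)&&(|v|,|k|\le B),\label{flux_error}
\end{align}
where $C_\zeta\coloneqq\zeta'(B)-\zeta'(-B)$.
\end{lemma}

\begin{proof}
We have $D_\zeta(a,b)=-\int_a^b\zeta'\beta_{a,b}'$, and integration by parts gives \eqref{D_formula}. A strictly convex $\zeta$ has $\zeta''((a,b))>0$, whence the strict inequality. For $v\ne k$, the left side of \eqref{commutator} equals $(v-k)D_\zeta(k,v)$, which is nonnegative. Lastly,
\begin{align*}
q_\zeta(v;k)-A'(k)\zeta(v|k)=\int_k^v(\zeta'(r)-\zeta'(k))(A'(r)-A'(k))\,dr.
\end{align*}
The second factor has constant sign and its integral is $A(v|k)$. This gives \eqref{flux_error}.
\end{proof}

\begin{lemma}[Monotonicity along lines]\label{monotone}
For $k\in\R$ let $w_k(x,t)\coloneqq\Phi(x,t)-kx+A(k)t$. If $\tau\ge0$ and both points belong to $Q$, then
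\begin{align*}
w_k(x+A'(k)\tau,t+\tau)\le w_k(x,t).
\end{align*}
\end{lemma}

\begin{proof}
Almost everywhere, $(\partial_t+A'(k)\partial_x)w_k=-A(u|k)\le0$. The claim follows on almost every line by Fubini's theorem, and on every line by continuity.
\end{proof}

We next introduce two Borel functions on $Q$ with values in $[-B,B]$:
\begin{align*}
a(x,t)\coloneqq\limsup_{y\to0^+}\frac{\Phi(x,t)-\Phi(x-y,t)}{y},\qquad
b(x,t)\coloneqq\liminf_{y\to0^+}\frac{\Phi(x+y,t)-\Phi(x,t)}{y}.
\end{align*}
They coincide with $u_-$ and $u_+$ where those limits exist. The subdifferential $\partial^-\Phi(z)$ at $z=(x,t)$ is the set of $p\in\R^2$ such that
\begin{align*}
\liminf_{z'\to z}\frac{\Phi(z')-\Phi(z)-p\cdot(z'-z)}{|z'-z|}\ge0.
\end{align*}
It is closed, and possibly empty. Restricting $z'$ to the horizontal line through $z$ shows that
\begin{align}\label{k_between}
(k,\xi)\in\partial^-\Phi(z)\quad\Longrightarrow\quad a(z)\le k\le b(z).
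\end{align}
The \emph{speed of descent} of $w_k$ at $z$ is
\begin{align*}
\theta_k(z)\coloneqq\sup\Big(\{0\}\cup\{-\xi-A(k):(k,\xi)\in\partial^-\Phi(z)\}\Big).
\end{align*}

Two standard facts about the Hausdorff measure $\Haus$ will be needed.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} Let $\nu\ge0$ be a Radon measure, $E$ a Borel set and $c>0$. If $\limsup_{r\to0^+}\nu(\disc_r(z))/(2r)\ge c$ for all $z\in E$, then $\nu(E)\ge c\,\Haus(E)$ \cite[Theorem 2.56]{AFP}.
\item\label{H2} If $\Haus(E)<\infty$, then almost every horizontal line meets $E$ in a finite set \cite[Theorem 7.7]{Mat}.
\end{enumerate}

\section{Construction of the shock curves}\label{curves}

From now on $\eta$ is strictly convex and $\mu_\eta$ is a Radon measure. This section describes the set $\{a<b\}$ of convex corners of $\Phi(\cdot,t)$. Note that this set contains $\Ju$.

\begin{proposition}[Existence of the shock curves]\label{curve_prop}
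The set $\{a<b\}$ is a disjoint union of countably many Borel sets $\Gamma_n$. Each $\Gamma_n$ lies in the graph of a Lipschitz function $h_n$ from $(t_0,t_1)$ to a compact subinterval of $(x_0,x_1)$. There is a null set $Z$ of times such that the following holds at every $(x,t)\in\Gamma_n$ with $t\notin Z$.
\begin{enumerate}[label=(\alph*)]
\item We have $\dot h_n(t)=\sigma(a,b)$ and
\begin{align*}
\frac{d}{dt}\Phi(h_n(t),t)=a\dot h_n(t)-A(a)=b\dot h_n(t)-A(b).
\end{align*}
\item For every $k\in\R$, $\theta_k(x,t)=\beta_{a,b}(k)$.
\item If $A$ is not affine on $[a,b]$, then $(x,t)\in\Ju$, with $u_-=a$ and $u_+=b$.
\end{enumerate}
\end{proposition}

\subsection{Lemmas used in the proof of Proposition \ref{curve_prop}}

The first lemma is a one-scale form of the central argument of \cite{DOW04}, which goes back to \cite{ALR}. Compare \cite{LO} for a quantitative version and \cite{CC} for general convex fluxes.

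\begin{lemma}[Descent produces entropy]\label{density}
Let $p=(k,\xi)$ satisfy $\theta\coloneqq-\xi-A(k)>0$. There are $\epsilon,c>0$, depending only on $p,A,\eta,B$, with the following property. If $\overline{\disc_r(z_0)}\subset Q$ and
\begin{align*}
g(z)\coloneqq\Phi(z)-\Phi(z_0)-p\cdot(z-z_0)\ge-\epsilon r\qquad\text{on }\overline{\disc_r(z_0)},
\end{align*}
then $\mu_\eta^+(\disc_r(z_0))\ge cr$.
\end{lemma}

\begin{proof}
For $\alpha>0$ let $F(v)\coloneqq(q_\eta(v;k),\,\eta(v|k)+\alpha)$. Since $u$ is a weak solution, $\operatorname{div}_{x,t}F(u)=\mu_\eta$. Also $\nabla g=(u-k,\,\theta-A(u)+A(k))$, so \eqref{commutator} gives
\begin{align*}
\nabla g\cdot F(u)\ge G(u),\qquad G(v)\coloneqq\theta\,\eta(v|k)+\alpha\big(\theta-A(v)+A(k)\big).
\end{align*}
Choose $d>0$ such that $|A(v)-A(k)|\le\theta/2$ when $|v-k|\le d$. For these $v$ we have $G(v)\ge\alpha\theta/2$. For $|v-k|\ge d$, strict convexity bounds $\eta(v|k)$ below by a positive constant. So we can fix $\alpha$ small enough that $G\ge2c_0$ on $[-B,B]$ for some $c_0>0$. Then fix $\epsilon\in(0,1)$ with $2\epsilon\max_{[-B,B]}|F|\le c_0$.

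Let $\phi\coloneqq(\epsilon r-g-2\epsilon|z-z_0|)_+$ in the disc, and $\phi\coloneqq0$ outside it. By hypothesis $\phi$ vanishes on the boundary circle, so it is Lipschitz, and $\phi\le2\epsilon r$. Hence
\begin{align*}
2\epsilon r\,\mu_\eta^+(\disc_r(z_0))\ge\int\phi\,d\mu_\eta
=\int_{\{\phi>0\}}\Big(\nabla g+2\epsilon\frac{z-z_0}{|z-z_0|}\Big)\cdot F(u)\,dz\ge c_0|\{\phi>0\}|.
\end{align*}
We have $|\nabla g|\le\Lambda$ for some $\Lambda=\Lambda(p,A,B)$. Thus $\{\phi>0\}$ contains the disc of radius $\epsilon r/(\Lambda+2)$ about $z_0$, and the lemma follows.
\end{proof}

\begin{lemma}[Size of the set of descent]\label{sigma_finite}
There is a Borel set $\Sigma\subset Q$ of $\sigma$-finite $\Haus$ measure such that $\theta_k=0$ on $Q\setminus\Sigma$ for all $k\in\R$.
\end{lemma}

\begin{proof}
Let $\Sigma\coloneqq\{z:\limsup_{r\to0^+}\mu_\eta^+(\disc_r(z))/r>0\}$. Its measure is $\sigma$-finite by \ref{H1}. If $\theta_k(z_0)>0$, there is $p=(k,\xi)\in\partial^-\Phi(z_0)$ with $\xi+A(k)<0$. The hypothesis of Lemma \ref{density} then holds for all small $r$, so $z_0\in\Sigma$.
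\end{proof}

\subsection{Proof of Proposition \ref{curve_prop}}

\emph{Step 1: the curves.} We use a covering argument familiar from the study of singularities of convex functions (see, e.g., \cite{Za}). Let $I\subset(x_0,x_1)$ be a compact interval with rational endpoints, and let $k_1<k_2$ be rational. Let $\Gamma(I,k_1,k_2)$ be the Borel set of those $(x,t)\in Q$ for which $x$ is interior to $I$ and
\begin{align*}
\Phi(y,t)-\Phi(x,t)\ge\max\{k_1(y-x),k_2(y-x)\}\qquad\text{for all }y\in I.
\end{align*}
The union of these sets is $\{a<b\}$. If $(x,t)$ and $(x',t')$ lie in the same set and $x\le x'$, then
\begin{align*}
(k_2-k_1)(x'-x)\le\Phi(x',t)-\Phi(x,t)+\Phi(x,t')-\Phi(x',t')\le2\Lip(\Phi)|t-t'|.
\end{align*}
So each set lies in the graph of a Lipschitz function from $(t_0,t_1)$ to $I$. Enumerate the sets and remove from each its predecessors. This gives the $\Gamma_n$ and $h_n$. Write $G_n$ for the graph of $h_n$.

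We choose the null set $Z$ so that, for $t\notin Z$:
\begin{enumerate}[label=(\roman*)]
\item all the functions $h_n$ and $\Phi(h_n(\cdot),\cdot)$ are differentiable at $t$;
\item all the functions $M_{I,k}\coloneqq\min_{y\in I}(\Phi(y,\cdot)-ky)$, with $I$ as above and $k$ rational, are differentiable at $t$;
\item for all $n$, $|\mu_\eta|\big(\disc_r(h_n(t),t)\setminus G_n\big)=o(r)$ as $r\to0^+$.
\end{enumerate}
The first two conditions concern countably many Lipschitz functions. The third holds for almost every $t$ by \ref{H1}, applied to $|\mu_\eta|\res(Q\setminus G_n)$ and subsets of $G_n$.

Now fix $z_0=(x,t)\in\Gamma_n$ with $t\notin Z$. Write $h=h_n$, $\sigma=\dot h(t)$, $a=a(z_0)$, $b=b(z_0)$, and
\begin{align*}
\ell(k)\coloneqq k\sigma-\frac{d}{dt}\Phi(h(t),t).
\end{align*}

\emph{Step 2: the subdifferential.} We claim that
\begin{align}\label{segment}
\partial^-\Phi(z_0)=\{(k,-\ell(k)):a\le k\le b\},\qquad\text{and}\qquad\ell\ge A\text{ on }[a,b].
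\end{align}
Let $(k,\xi)\in\partial^-\Phi(z_0)$. Then $k\in[a,b]$ by \eqref{k_between}. Approaching $z_0$ along $G_n$ from both time directions gives $\frac{d}{dt}\Phi(h(t),t)=k\sigma+\xi$, that is, $\xi=-\ell(k)$.

Conversely, let $k\in(a,b)$ be rational. Then $x$ is an interior minimum point of $y\mapsto\Phi(y,t)-ky$ on some rational interval $I$. For $y\in I$,
\begin{align*}
\Phi(y,t')-ky\ge M_{I,k}(t')=\Phi(x,t)-kx+\dot M_{I,k}(t)(t'-t)+o(|t'-t|).
\end{align*}
So $(k,\dot M_{I,k}(t))\in\partial^-\Phi(z_0)$, and by the previous paragraph this point is $(k,-\ell(k))$. Since $\partial^-\Phi(z_0)$ is closed, it contains the whole segment.

Finally, for $k\in[a,b]$ we now know that $(0,A(k)-\ell(k))\in\partial^-w_k(z_0)$. Lemma \ref{monotone} forces $A(k)-\ell(k)\le0$.

\emph{Step 3: the Rankine--Hugoniot relation.} Suppose that $\ell(b)>A(b)$. Put $p\coloneqq(b,-\ell(b))$ and $g(z)\coloneqq\Phi(z)-\Phi(z_0)-p\cdot(z-z_0)$. By the definition of $b$, there are $y_j\to0^+$ such that the points $z_j\coloneqq(x+y_j,t)$ satisfy $g(z_j)=o(y_j)$. With $r_j\coloneqq y_j/(1+\Lip(h))$, we have
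\begin{align*}
\disc_{r_j}(z_j)\subset\disc_{2y_j}(z_0)\setminus G_n.
\end{align*}
Because $p\in\partial^-\Phi(z_0)$, we also have $g-g(z_j)\ge-o(r_j)$ on the closure of $\disc_{r_j}(z_j)$. Lemma \ref{density}, centered at $z_j$, gives $\mu_\eta^+(\disc_{r_j}(z_j))\ge cr_j$ for large $j$. This contradicts (iii). Hence $\ell(b)=A(b)$. The same argument with points to the left of $z_0$ gives $\ell(a)=A(a)$.

Therefore $\ell$ is the chord of $A$ over $[a,b]$. This is part (a). Part (b) follows from \eqref{segment}.

\emph{Step 4: the one-sided limits.} Suppose that $A$ is not affine on $[a,b]$. Then $A'(a)<\sigma<A'(b)$. For small $y>0$ put $\tau\coloneqq y/(A'(b)-\sigma)$. By Lemma \ref{monotone},
\begin{align*}
w_b(x+y,t)\le w_b(x-\sigma\tau,t-\tau)=w_b(h(t-\tau),t-\tau)+o(\tau)=w_b(x,t)+o(y).
\end{align*}
The last equality holds because, by part (a), $w_b$ has derivative zero along the curve at time $t$. So the upper limit of $(\Phi(x+y,t)-\Phi(x,t))/y$ is at most $b$. Its lower limit is $b$ by definition. Thus $u_+$ exists and equals $b$.

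Taking $\tau\coloneqq y/(\sigma-A'(a))$ gives in the same way $w_a(x-y,t)\le w_a(x,t)+o(y)$. Thus $u_-$ exists and equals $a$. This proves part (c). \qed

\section{Main proposition}\label{mainprop_section}

Theorem \ref{main} rests on the following pair of inequalities.

\begin{proposition}[Main proposition]\label{mainprop}
Suppose that $\mu_\eta$ is a Radon measure for a strictly convex $\eta$, and let $\zeta$ be convex.
\begin{enumerate}[label=(\alph*)]
\item If $\zeta\in C^1(\R)$, then for every nonnegative $\phi\in C_c^\infty(Q)$,
\begin{align*}
\langle\mu_\zeta,\phi\rangle\le\int_{\Ju}\phi\,D_\zeta\,d\lambda,
\end{align*}
where the right side may be $+\infty$.
\item If $\mu_\zeta$ is a Radon measure, then $\mu_\zeta\res\Ju\ge D_\zeta\,\lambda\res\Ju$ in $Q$.
\end{enumerate}
\end{proposition}

Each part comes from a lemma. The first lemma is valid for every weak solution, since its proof makes no use of $\eta$. We write
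\begin{align*}
m_k\coloneqq\partial_t(u-k)_++\partial_x\big(\one_{\{u>k\}}(A(u)-A(k))\big)\in\mathcal D'(Q).
\end{align*}
A sum of nonnegative terms over an arbitrary index set means the supremum of its finite partial sums.

\begin{lemma}[Entropy is produced only by descent]\label{descent}
Let $k\in\R$ and let $\phi\in C_c^\infty(Q)$ be nonnegative. If $\Theta$ is measurable and $\sum_x\phi(x,t)\theta_k(x,t)\le\Theta(t)$ for almost every $t$, then
\begin{align*}
\langle m_k,\phi\rangle\le\int_{t_0}^{t_1}\Theta(t)\,dt.
\end{align*}
\end{lemma}

\begin{lemma}[Production on a curve]\label{on_curve}
Let $\zeta$ be convex and suppose that $\mu_\zeta$ is a Radon measure. Let $h_n,\Gamma_n$ be as in Proposition \ref{curve_prop}. Then the restriction of $\mu_\zeta$ to the graph of $h_n$ has the form $\rho(t)\,dt$ with $\rho\in L^\infty(t_0,t_1)$. Moreover, $\rho(t)\ge D_\zeta(u_-,u_+)$ for almost every $t$ such that $(h_n(t),t)\in\Gamma_n\cap\Ju$.
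\end{lemma}

\subsection{Lemma \ref{descent} and Lemma \ref{on_curve} imply main proposition}

The sets $\Gamma_n\cap\Ju$ partition $\Ju\cap Q$. Hence part (b) follows from Lemma \ref{on_curve}.

For part (a), let $\Sigma$ be given by Lemma \ref{sigma_finite}, and put $\Sigma_k\coloneqq\Sigma\cap\{a=b=k\}$. These are pairwise disjoint Borel subsets of a set of $\sigma$-finite measure. So $\Haus(\Sigma_k)=0$ for all but countably many $k$.

Fix such a $k$. Almost every time $t$ lies outside $Z$ and outside the projection of $\Sigma_k$ to the time axis. Suppose that $\theta_k(x,t)>0$ at such a time. Then $(x,t)\in\Sigma$, and $a\le k\le b$ by \eqref{k_between}. As $(x,t)\notin\Sigma_k$, we must have $a<b$. Proposition \ref{curve_prop}(b) gives $\beta_{a,b}(k)=\theta_k(x,t)>0$, and then $(x,t)\in\Ju$ by Proposition \ref{curve_prop}(c). Lemma \ref{descent} therefore yields
\begin{align}\label{mk_bound}
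\langle m_k,\phi\rangle\le\int_{\Ju}\phi\,\beta_{u_-,u_+}(k)\,d\lambda\qquad\text{for all but countably many }k.
\end{align}

On $[-B,B]$, the function $\zeta$ differs from $v\mapsto\int_{(-B,B)}(v-k)_+\,\zeta''(dk)$ by an affine function. Affine entropies have zero production, so
\begin{align*}
\langle\mu_\zeta,\phi\rangle=\int_{(-B,B)}\langle m_k,\phi\rangle\,\zeta''(dk).
\end{align*}
Since $\zeta\in C^1$, the measure $\zeta''$ gives no mass to countable sets. We integrate \eqref{mk_bound} against it. Tonelli's theorem applies because $\lambda\res\Ju$ is $\sigma$-finite, and \eqref{D_formula} gives part (a). \qed

\subsection{Proof of Lemma \ref{descent}}

We may assume that $\int\Theta<\infty$. We pass to the frame moving with speed $A'(k)$. Put $w(x,t)\coloneqq w_k(x+A'(k)t,t)$, and compose $u$, $\phi$ and $\theta_k$ with the same shear, keeping their names. Then
\begin{align*}
w_x=u-k,\qquad f\coloneqq-w_t=A(u|k)\ge0,\qquad m_k=\partial_t(w_x)_++\partial_x\big(f\one_{\{w_x>0\}}\big).
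\end{align*}
In particular, $f=0$ almost everywhere on $\{w_x=0\}$. By the definition of $\theta_k$,
\begin{align}\label{theta_moving}
(0,\xi)\in\partial^-w(y,t)\quad\Longrightarrow\quad-\xi\le\theta_k(y,t).
\end{align}

For small $\delta>0$ we define, in a fixed neighborhood of the support of $\phi$, the Lipschitz functions
\begin{align*}
M_\delta(x,t)\coloneqq\min_{x-\delta\le y\le x}w(y,t),\qquad P_\delta\coloneqq\frac{w-M_\delta}{\delta}.
\end{align*}
We record whether the minimum is attained at an endpoint, and define an approximate flux:
\begin{gather*}
\mathcal R\coloneqq\{M_\delta=w\},\qquad\mathcal L\coloneqq\{(x,t):M_\delta(x,t)=w(x-\delta,t)\}\setminus\mathcal R,\\
F_\delta(x,t)\coloneqq f(x,t)\one_{\mathcal L}(x+\delta,t).
\end{gather*}

\emph{Step 1: convergence.} The functions $P_\delta$ and $F_\delta$ are bounded uniformly in $\delta$. Where $w_x$ exists, $P_\delta\to(w_x)_+$ as $\delta\to0^+$. If $w_x(x,t)>0$, then $(x+\delta,t)\in\mathcal L$ for all small $\delta$. If $w_x(x,t)<0$, then $(x+\delta,t)\notin\mathcal L$ for all small $\delta$. Since $f$ vanishes almost everywhere on $\{w_x=0\}$, we conclude that
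\begin{align}\label{convergence}
P_\delta\to(w_x)_+,\qquad F_\delta\to f\one_{\{w_x>0\}}\qquad\text{almost everywhere.}
\end{align}

\emph{Step 2: a discrete entropy inequality.} Two Lipschitz functions have the same gradient almost everywhere on the set where they agree. So $\delta\,\partial_tP_\delta=0$ almost everywhere on $\mathcal R$, and
\begin{align*}
\delta\,\partial_tP_\delta(x,t)=-f(x,t)+f(x-\delta,t)\qquad\text{almost everywhere on }\mathcal L.
\end{align*}
Let $(x,t)\notin\mathcal R\cup\mathcal L$ be a point where $M_\delta$ is differentiable. The minimum is attained at some $y\in(x-\delta,x)$. For $(y',t')$ near $(y,t)$ we have $w(y',t')\ge M_\delta(x,t')$, with equality at $(y,t)$. Hence $(0,\partial_tM_\delta(x,t))\in\partial^-w(y,t)$, and \eqref{theta_moving} gives $-\partial_tM_\delta(x,t)\le\theta_k(y,t)$. The three cases together show that, almost everywhere,
\begin{align*}
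\delta\,\partial_tP_\delta(x,t)\le-(f\one_{\mathcal R^c})(x,t)+F_\delta(x-\delta,t)+\sum_{x-\delta<y<x}\theta_k(y,t).
\end{align*}

If $(x,t)\in\mathcal R$ and $(x+\delta,t)\in\mathcal L$, then $x$ minimizes $w(\cdot,t)$ on $[x-\delta,x+\delta]$. At almost every such point $w_x=0$, and so $f=0$. This proves $F_\delta\le f\one_{\mathcal R^c}$ almost everywhere. Consequently
\begin{align}\label{discrete}
\partial_tP_\delta(x,t)+\frac{F_\delta(x,t)-F_\delta(x-\delta,t)}{\delta}\le\frac1\delta\sum_{x-\delta<y<x}\theta_k(y,t)\qquad\text{almost everywhere.}
\end{align}

\emph{Step 3: the limit.} Let $\epsilon>0$ and $\phi_\epsilon\coloneqq(\phi-\epsilon)_+$. If $\delta\|\phi_x\|_\infty\le\epsilon$, then $\phi_\epsilon(x,t)\le\phi(y,t)$ whenever $|x-y|\le\delta$. Multiply \eqref{discrete} by $\phi_\epsilon$ and integrate in $x$. For almost every $t$, the result is at most
\begin{align*}
\frac1\delta\int\sum_{x-\delta<y<x}\phi(y,t)\theta_k(y,t)\,dx=\sum_y\phi(y,t)\theta_k(y,t)\le\Theta(t).
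\end{align*}
Only countably many terms are nonzero here, because $\Theta(t)<\infty$. Integrating in $t$ and moving the derivative and the difference quotient onto $\phi_\epsilon$, we find
\begin{align*}
-\iint\Big(P_\delta\,\partial_t\phi_\epsilon+F_\delta\,\frac{\phi_\epsilon(x+\delta,t)-\phi_\epsilon(x,t)}{\delta}\Big)\,dx\,dt\le\int\Theta\,dt.
\end{align*}
Let $\delta\to0^+$, using \eqref{convergence}, and then let $\epsilon\to0^+$. By dominated convergence the left side tends to $\langle m_k,\phi\rangle$. \qed

\subsection{Proof of Lemma \ref{on_curve}}

Write $h=h_n$. For a bounded function $V$ of $(x,t)$ and small $\delta>0$, put
\begin{align*}
[V]_\delta^\pm(t)\coloneqq\frac1\delta\int_0^\delta V(h(t)\pm y,t)\,dy,\qquad
N_\delta^\pm\coloneqq[q_\zeta(u)]_\delta^\pm-\dot h\,[\zeta(u)]_\delta^\pm.
\end{align*}
Let $\chi\in C_c^\infty(t_0,t_1)$. Testing $\mu_\zeta$ gives
\begin{align*}
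\int\chi(t)\Big(1-\frac{|x-h(t)|}{\delta}\Big)_+d\mu_\zeta=\int\chi\,(N_\delta^+-N_\delta^-)\,dt+O(\delta).
\end{align*}
As $\delta\to0^+$, the left side tends to the integral of $\chi$ against $\mu_\zeta$ over the graph of $h$. The $N_\delta^\pm$ are uniformly bounded. So $\mu_\zeta=\rho\,dt$ on the graph, where $\rho$ is the weak* limit of $N_\delta^+-N_\delta^-$ in $L^\infty(t_0,t_1)$.

Let $E\coloneqq\{t\notin Z:(h(t),t)\in\Gamma_n\cap\Ju\}$. On $E$ we regard $a=u_-$, $b=u_+$ and $\sigma=\dot h=\sigma(a,b)$ as bounded measurable functions of $t$. There $[u]_\delta^+\to b$ and $[u]_\delta^-\to a$ pointwise. By \eqref{potential},
\begin{align*}
\frac{d}{dt}[\Phi]_\delta^\pm=\dot h\,[u]_\delta^\pm-[A(u)]_\delta^\pm.
\end{align*}
The functions $[\Phi]_\delta^\pm$ are uniformly Lipschitz and converge uniformly to $\Phi(h(\cdot),\cdot)$. So their derivatives converge weak*. With Proposition \ref{curve_prop}(a), this gives
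\begin{align}\label{weak_traces}
[A(u)]_\delta^+\to A(b),\qquad[A(u)]_\delta^-\to A(a)\qquad\text{weak* in }L^\infty(E).
\end{align}

Since $\sigma\le A'(b)$, inequality \eqref{flux_error} implies $q_\zeta(v;b)-\sigma\zeta(v|b)\ge-C_\zeta A(v|b)$ for $|v|\le B$. Equivalently,
\begin{align*}
q_\zeta(v)-\sigma\zeta(v)\ge q_\zeta(b)-\sigma\zeta(b)+\zeta'(b)\big(A(v)-A(b)-\sigma(v-b)\big)-C_\zeta A(v|b).
\end{align*}
The last two terms are linear combinations of $v-b$ and $A(v)-A(b)$, with coefficients in $L^\infty(E)$. Substitute $v=u(h(t)+y,t)$ and average over $y\in(0,\delta)$. By \eqref{weak_traces},
\begin{align*}
N_\delta^+\ge q_\zeta(b)-\sigma\zeta(b)+e_\delta^+,\qquad e_\delta^+\to0\text{ weak* in }L^\infty(E).
\end{align*}
On the left we have $\sigma\ge A'(a)$, so $q_\zeta(v;a)-\sigma\zeta(v|a)\le C_\zeta A(v|a)$. The same reasoning gives
\begin{align*}
N_\delta^-\le q_\zeta(a)-\sigma\zeta(a)+e_\delta^-,\qquad e_\delta^-\to0\text{ weak* in }L^\infty(E).
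\end{align*}
Subtracting and letting $\delta\to0^+$, we obtain $\rho\ge D_\zeta(a,b)$ almost everywhere on $E$. \qed

\section{Main proposition implies main theorem}\label{conclusion}

As in \cite{Ma}, we treat the opposite sign by reversing space and time. The function $u(-x,-t)$ is a weak solution in $-\Omega$. This reflection changes the sign of every entropy production and exchanges $u_-$ with $u_+$. We apply Propositions \ref{curve_prop} and \ref{mainprop} to both solutions, on countably many rectangles covering the domain. It follows that $J$ lies in countably many Lipschitz graphs.

Let $\zeta$ be convex. By \eqref{D_formula}, $D_\zeta\ge0$ on $\Ju$ and $D_\zeta\le0$ on $\Jd$. If $\mu_\zeta$ is a Radon measure, Proposition \ref{mainprop}(b) gives
\begin{align}\label{lower_bounds}
\mu_\zeta\res\Ju\ge D_\zeta\,\lambda\res\Ju\ge0,\qquad\mu_\zeta\res\Jd\le D_\zeta\,\lambda\res\Jd\le0.
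\end{align}
In particular $D_\zeta$ is locally integrable. The choice $\zeta=\eta$ proves part (a) of Theorem \ref{main}.

Conversely, let $\zeta\in C^1$ be convex with $D_\zeta$ locally integrable. Proposition \ref{mainprop}(a) gives
\begin{align}\label{upper_bounds}
D_\zeta\,\lambda\res\Jd\le\mu_\zeta\le D_\zeta\,\lambda\res\Ju\qquad\text{in }\mathcal D'(\Omega).
\end{align}
Thus $\mu_\zeta$ is a Radon measure which vanishes outside $J$. Now \eqref{lower_bounds} applies, and together with \eqref{upper_bounds} it yields \eqref{chain_rule}.

If $\zeta''\le\kappa\eta''$, then $|D_\zeta|\le\kappa|D_\eta|$ by \eqref{D_formula}, so $D_\zeta$ is locally integrable. Formula \eqref{chain_rule} for $\zeta$ and \eqref{lower_bounds} for $\eta$ then give $\mu_\zeta^\pm\le\kappa\mu_\eta^\pm$. This proves part (b).

Suppose that $\mu_\eta^+$ vanishes on every Lipschitz graph. Then $\mu_\eta^+(\Ju)=0$. Since $D_\eta>0$ on $\Ju$, \eqref{lower_bounds} shows that $\lambda(\Ju)=0$. By Proposition \ref{mainprop}(a), $\mu_\zeta\le0$ for every convex $\zeta\in C^1$. Mollifying the entropy extends this to every convex $\zeta$. The reverse implication in part (c) is immediate. Theorem \ref{main} is proved. \qed

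\begin{proof}[Proof of Corollary \ref{uniqueness}]
The distribution $\mu-\mu_\eta$ is nonnegative, so $\mu_\eta$ is a Radon measure and $\mu_\eta^+\le\mu$. By Theorem \ref{main}(c), $u$ is entropic for all convex entropies in $\{t>0\}$. Panov's trace theorem \cite{Pa05} states that a bounded weak solution with this property has an essential limit in $L^1_{\rm loc}$ as $t\to0^+$, with no nondegeneracy condition on the flux. This limit must be the weak* limit $u^0$. Hence $u$ is the Kruzhkov solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{all_entropies}]
Write $\zeta=\zeta_1-\zeta_2$ with $\zeta_1,\zeta_2\in C^2$ convex. Theorem \ref{main}(b) applies to both, so \eqref{chain_rule} holds for $\zeta$ by linearity. The integral formula in \eqref{D_formula} gives $|D_\zeta|\le c^{-1}\max_{[-B,B]}|\zeta''|\,|D_\eta|$. Now use Theorem \ref{main}(a).
\end{proof}

\section{Main theorem implies stability}\label{stability_section}

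Throughout this section the hypotheses of Theorem \ref{stability} are in force, and $C$ depends only on $A,\eta,B$. Changing $A$ outside $[-B,B]$, we may assume $\inf A''>0$. Then the Legendre transform $A^*$ is $C^1$, and $(A^*)'=(A')^{-1}$. For a function $\varphi$ with $\Lip(\varphi)\le B$, put $H_0\varphi\coloneqq\varphi$ and
\begin{align*}
H_\tau\varphi(x)\coloneqq\min_y\Big[\varphi(y)+\tau A^*\Big(\frac{x-y}{\tau}\Big)\Big]\qquad(\tau>0).
\end{align*}
By the Hopf--Lax formula, $(x,\tau)\mapsto H_\tau\varphi(x)$ is a potential of the Kruzhkov solution with data $\varphi'$. That solution is bounded by $B$ and satisfies condition E \cite[Sections 3.3 and 3.4]{Ev}. Consequently, for any interval $I$,
\begin{align}\label{oleinik}
\TV\big((H_\tau\varphi)';I\big)\le C|I|/\tau\qquad\text{if }|I|\ge\tau.
\end{align}

\subsection{Lemmas used in the proof of Theorem \ref{stability}}

The first lemma compares $u$ with the Kruzhkov solution restarted from $u(\cdot,t)$.

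\begin{lemma}[Restarting the entropic evolution]\label{restart}
The function $\Psi(x,t)\coloneqq H_{T-t}[\Phi(\cdot,t)](x)$ is Lipschitz on $\R\times[0,T]$ and nonincreasing in $t$. For $0\le t^*<T$,
\begin{align*}
\int_{-R}^R\big(\Psi(x,t^*)-\Phi(x,T)\big)\,dx\le\kappa\int_{\Delta\cap\{t>t^*\}}(T-t)\,d\mu_\eta^+.
\end{align*}
\end{lemma}

\begin{proof}
Let $t<T$, let $y$ be a minimizer in the definition of $\Psi(x,t)$, and define $k$ by
\begin{align}\label{characteristic}
x=y+(T-t)A'(k).
\end{align}
Minimality and $\Lip(\Phi(\cdot,t))\le B$ give $|k|\le B$. Using $A^*(A'(k))=kA'(k)-A(k)$, we can thus write
\begin{align*}
\Psi(x,t)=\min_{|k|\le B}\big[w_k\big(x-(T-t)A'(k),t\big)+kx-A(k)T\big].
\end{align*}
So $\Psi$ is Lipschitz, and it is nonincreasing in $t$ by Lemma \ref{monotone}.

Suppose that $0<t<T$ and that $\partial_t\Psi(x,t)$ exists. For $(y',t')$ near $(y,t)$,
\begin{align*}
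\Phi(y',t')\ge\Psi(x,t')-(T-t')A^*\Big(\frac{x-y'}{T-t'}\Big),
\end{align*}
with equality at $(y,t)$. At that point the right side has gradient $(k,\partial_t\Psi(x,t)-A(k))$. Hence
\begin{align}\label{psi_descent}
-\partial_t\Psi(x,t)\le\theta_k(y,t).
\end{align}

Cover the half-plane by countably many rectangles. By Lemma \ref{sigma_finite} and \ref{H2}, almost every $t$ has the following two properties: the conclusions of Proposition \ref{curve_prop} hold at time $t$, and only countably many $y$ satisfy $\sup_k\theta_k(y,t)>0$. Fix such a $t$.

If $\theta_k(y,t)>0$ and $a(y,t)=b(y,t)$, then $y$ determines $k$ by \eqref{k_between}, and hence $x$ by \eqref{characteristic}. So these $y$ account for only countably many $x$. At every other $y$ with $\theta_k(y,t)>0$, we have $(y,t)\in\Ju$ and $\theta_k(y,t)=\beta_{u_-,u_+}(k)$. Also $(y,t)\in\Delta$ when $|x|\le R$. We bound the right side of \eqref{psi_descent} by the sum over all these $y$, and change variables from $x$ to $k$ in each term. For almost every $t$ this gives
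\begin{align*}
-\int_{-R}^R\partial_t\Psi\,dx
&\le(T-t)\sum_{y:\,(y,t)\in\Ju\cap\Delta}\int\beta_{u_-,u_+}(k)A''(k)\,dk\\
&\le\kappa(T-t)\sum_{y:\,(y,t)\in\Ju\cap\Delta}D_\eta(u_-,u_+).
\end{align*}
Integrate over $(t^*,T)$ and apply \eqref{lower_bounds}.
\end{proof}

The next two lemmas are proved in the appendix. Put
\begin{align*}
I_t\coloneqq\{x:|x|\le R+s(T-t)\},\qquad e(t)\coloneqq\|u(\cdot,t)-\bar u(\cdot,t)\|_{L^1(I_t)},\qquad\mass\coloneqq\mu_\eta^+(\Delta).
\end{align*}

\begin{lemma}[Interpolation]\label{interpolation}
If $g$ is Lipschitz on a bounded interval $I$ and $0<d\le|I|$, then
\begin{align*}
\|g'\|_{L^1(I)}\le8d^{-1}\|g\|_{L^1(I)}+5d\,\TV(g';I).
\end{align*}
\end{lemma}

\begin{lemma}[Approximate contraction]\label{contraction}
Let $R\ge T$. For almost every $t\in(T/2,T)$, we have $e(T)\le e(t)+C\sqrt{R\,\mass}$.
\end{lemma}

\subsection{Proof of Theorem \ref{stability}}

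We have $\Psi(\cdot,0)=\bar\Phi(\cdot,T)$ and $\Psi(\cdot,T)=\Phi(\cdot,T)$. Since $T$ is arbitrary, Lemma \ref{restart} with $t^*=0$ gives both $\Phi\le\bar\Phi$ and \eqref{weak_stability}.

To pass from potentials to $L^1$ we interpolate with condition E, an idea used by Nessyahu and Tadmor \cite{NT}. As $u$ need not have bounded variation, we do so one dyadic time scale at a time. Let $R\ge T$. We may assume $\mass\le R$, since otherwise \eqref{strong_stability} follows from $|u|,|\bar u|\le B$. Note that $2R\le|I_t|\le CR$.

Fix $t\in(0,T)$. For $j\ge0$ put $\tau_j\coloneqq2^{-j}t$ and
\begin{gather*}
\Psi_j\coloneqq H_{\tau_j}[\Phi(\cdot,t-\tau_j)],\qquad g_j\coloneqq\Psi_j-\Psi_{j+1},\\
\mass_j(t)\coloneqq\mu_\eta^+\big(\{(x,t')\in\Delta:t-\tau_j<t'<t\}\big).
\end{gather*}
Apply Lemma \ref{restart} with $(R+s(T-t),t)$ in place of $(R,T)$. It shows that $0\le g_j\le\Psi_j-\Phi(\cdot,t)$. Together with \eqref{oleinik}, it gives
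\begin{align*}
\|g_j\|_{L^1(I_t)}\le\kappa\tau_j\mass_j(t),\qquad\TV(g_j';I_t)\le CR/\tau_j.
\end{align*}
If $\mass_j(t)=0$, then $g_j=0$ on $I_t$. Otherwise we use Lemma \ref{interpolation} with $d=\tau_j\sqrt{\mass_j(t)/R}\le R$. In both cases $\|g_j'\|_{L^1(I_t)}\le C\sqrt{R\,\mass_j(t)}$.

Now $\Psi_0'=\bar u(\cdot,t)$. Also $\Psi_j\to\Phi(\cdot,t)$ uniformly, so $\Psi_j'\to u(\cdot,t)$ weak*. By lower semicontinuity of the norm,
\begin{align*}
e(t)\le C\sum_{j\ge0}\sqrt{R\,\mass_j(t)}.
\end{align*}
Fubini's theorem gives $\int_0^T\mass_j(t)\,dt\le2^{-j}T\mass$. So by the Cauchy--Schwarz inequality,
\begin{align*}
\frac1T\int_0^Te(t)\,dt\le C\sum_{j\ge0}2^{-j/2}\sqrt{R\,\mass}\le C\sqrt{R\,\mass}.
\end{align*}
Averaging Lemma \ref{contraction} over $t\in(T/2,T)$ now proves \eqref{strong_stability}.

It remains to check sharpness. Take $A(v)=\eta(v)=v^2/2$ and $B=R=T=1$, so that $s=\kappa=1$.

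First let $u(x,t)=\sgn x$. Then $(\bar\Phi-\Phi)(x,1)=\frac12(1-|x|)^2$ on $[-1,1]$, and $\mu_\eta=\frac23\,dt$ on the line $x=0$. Both sides of \eqref{weak_stability} equal $1/3$.

Next let $u^0=0$ and $0<\alpha\le1$. For $t\le1$, let $u$ be $\alpha$-periodic in $x$, with
\begin{align*}
u(x,t)=\alpha\sgn(x)\,\one_{\{|x|<\alpha t/2\}}\qquad\text{for }|x|\le\alpha/2.
\end{align*}
Each jump satisfies the Rankine--Hugoniot relation. Continue $u$ for $t>1$ by the Kruzhkov solution. Here $\bar u=0$, and the left side of \eqref{strong_stability} equals $2\alpha$. At most $5/\alpha$ upward jumps meet $\Delta$, and each produces entropy at the rate $2\alpha^3/3$. So $\mu_\eta^+(\Delta)\le4\alpha^2$. Letting $\alpha\to0^+$ excludes every exponent larger than $1/2$. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{interpolation}}

Divide $I$ into open intervals of equal length $l\in[d/2,d]$. Let $K$ be one of them. Let $c$ be the mean of $g'$ on $K$, and put $V\coloneqq\TV(g';K)$. Then $|g'-c|\le V$ almost everywhere on $K$, so $g$ is within $lV$ of an affine function of slope $c$. Such a function has $L^1(K)$ norm at least $|c|l^2/4$. Thus $|c|l^2/4\le\|g\|_{L^1(K)}+l^2V$, and
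\begin{align*}
\|g'\|_{L^1(K)}\le l|c|+lV\le4l^{-1}\|g\|_{L^1(K)}+5lV.
\end{align*}
Summing over $K$ finishes the proof. \qed

\subsection{Proof of Lemma \ref{contraction}}

We double the variables with error terms, following \cite{Kr,Ku,BP}. This method needs a whole family of entropies, which Theorem \ref{main}(b) supplies. Assume $\mass<\infty$. For $\delta>0$ and $k,l\in[-B,B]$, put
\begin{align*}
E(r)\coloneqq\sqrt{r^2+\delta^2},\qquad F(k,l)\coloneqq\int_l^kE'(r-l)A'(r)\,dr.
\end{align*}
Then $F(\cdot,l)$ is an entropy flux for $E(\cdot-l)$, and $|F(k,l)|\le sE(k-l)$. Since $0<E''\le1/\delta$, Theorem \ref{main}(b) gives, for each constant $l$,
\begin{align}\label{for_u}
\partial_tE(u-l)+\partial_xF(u,l)\le C\delta^{-1}\mu_\eta^+.
\end{align}

For each constant $k$, the Kruzhkov solution satisfies $\partial_tE(k-\bar u)+\partial_xF(\bar u,k)\le0$. The lack of symmetry of $F$ is controlled by
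\begin{align*}
\big|\partial_l\big(F(k,l)-F(l,k)\big)\big|
=\Big|\int_l^kE''(r-l)\big(A'(r)-A'(l)\big)\,dr\Big|
\le C\int_0^\infty rE''(r)\,dr=C\delta.
\end{align*}
By \eqref{oleinik}, $\bar u_x$ is a Radon measure in $\{t>0\}$. Therefore
\begin{align}\label{for_ubar}
\partial_tE(k-\bar u)+\partial_xF(k,\bar u)\le C\delta|\bar u_x|.
\end{align}

The right sides of \eqref{for_u} and \eqref{for_ubar} do not depend on $l$ or $k$. Let $\phi\ge0$ be a test function supported in $\{t>0\}$, and let $\omega_\epsilon$ be a standard mollifier on $\R^2$. Test \eqref{for_u} in the variable $z$, with $l=\bar u(z')$, against $\phi(z)\omega_\epsilon(z-z')$. Test \eqref{for_ubar} in the variable $z'$, with $k=u(z)$, against the same function. Integrate each inequality in the remaining variable and add. The derivatives of $\omega_\epsilon$ cancel, and letting $\epsilon\to0^+$ yields
\begin{align*}
\partial_tE(u-\bar u)+\partial_xF(u,\bar u)\le C\delta^{-1}\mu_\eta^++C\delta|\bar u_x|.
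\end{align*}

We integrate this over the part of $\Delta$ between two times, using cutoffs supported inside $\Delta$. The lateral terms have a favorable sign because $|F|\le sE$. By \eqref{oleinik}, $|\bar u_x|(\Delta\cap\{t>T/2\})\le CR$. Also $|r|\le E(r)\le|r|+\delta$. Hence, for almost all $t<t'$ in $(T/2,T)$,
\begin{align*}
e(t')\le e(t)+C\big(\delta^{-1}\mass+\delta R\big).
\end{align*}
Weak* continuity in time gives $e(T)\le\liminf_{t'\to T^-}e(t')$. To conclude, take $\delta=\sqrt{\mass/R}$, or let $\delta\to0^+$ along a sequence if $\mass=0$. \qed

\end{document}
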